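\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\lip}{lip}
\newcommand{\dist}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\vv}{\mathfrak v}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Heat}{\mathsf H}
\newcommand{\HH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\numberwithin{equation}{section}

\title{A Weyl law for all compact $\RCD(K,N)$ spaces}
\author{Claude}
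\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl law for every compact $\RCD(K,N)$ space of rectifiable dimension $n\ge2$. If $N<n+4+\frac4{n-1}$, it is the classical one. At this threshold $N(\lambda)/(\lambda^{n/2}\log\lambda)$ converges. Above it $N(\lambda)/\lambda^{\beta/2}$ converges, where $2\beta=n-1+\sqrt{(n-1)(N-1)}$. In the last two cases the limit is a universal multiple of the Hausdorff measure of the singular set. The threshold and the rates are optimal. In particular, the classical law holds on all compact $\RCD(-1,N)$ spaces exactly when $N<9$.
\end{abstract}

\maketitle

\section{Introduction}

On a closed Riemannian $n$-manifold $X$, the number $N(\lambda)$ of Laplace eigenvalues not exceeding $\lambda$ satisfies
\begin{equation}\label{regular}
\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{n/2}}=\frac{\omega_n}{(2\pi)^n}\HH^n(X)\in(0,\infty).
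\end{equation}
We ask what replaces this formula on a compact $\RCD(K,N)$ space $(X,\dist,\m)$ other than a point, for instance on a Ricci limit space.

Such a space has a rectifiable dimension $n$: the set $\cR$ of points whose only tangent cone is $\R^n$ has full measure \cite{BS}. Its complement $\cS$ is the singular set. Ambrosio, Honda and Tewodrose \cite{AHT} and Zhang and Zhu \cite{ZZ} obtained the classical asymptotics under an integrability hypothesis on $r^n/\m(B_r(x))$. The hypothesis holds on non-collapsed spaces, and also when $n=1$ \cite{IKY}.

Dai, Honda, Pan and Wei \cite{DHPW} discovered that \eqref{regular} can fail. Starting from the Grushin halfplanes of \cite{PW}, they built for each $d>2$ a space with $n=2$, $N$ large and $N(\lambda)\sim c\lambda^{d/2}$. They also built an $\RCD(-1,10)$ space with $N(\lambda)\sim\frac1{4\pi}\lambda\log\lambda$. We show that both kinds of asymptotics are cases of a law which holds for every space. Put
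\[
N_n=n+4+\frac4{n-1},\qquad \beta=\beta(n,N)=\frac{n-1+\sqrt{(n-1)(N-1)}}2 .
\]
As in \cite{DHPW}, Hausdorff measures are defined by coverings with balls. We give a ball of radius $r$ the weight $\omega_dr^d$, where $\omega_d=\pi^{d/2}/\Gamma(1+d/2)$.

\begin{thm}\label{main}
Let $(X,\dist,\m)$ be a compact $\RCD(K,N)$ space of rectifiable dimension $n$, with $2\le n<N$.
\begin{enumerate}
\item If $N<N_n$, then \eqref{regular} holds.
\item If $N=N_n$, then
\[\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{n/2}\log\lambda}=c(n,N)\,\HH^n(\cS)<\infty.\]
\item If $N>N_n$, then
\[\lim_{\lambda\to\infty}\frac{N(\lambda)}{\lambda^{\beta/2}}=c(n,N)\,\HH^\beta(\cS)=c(n,N)\,\HH^\beta(X)<\infty.\]
\end{enumerate}
The constant $c(n,N)>0$ depends only on $n$ and $N$, and is given in \eqref{constants}.
\end{thm}

\begin{thm}\label{sharp}
For all $n\ge2$ and $N\ge N_n$, there is a compact $\RCD(-1,N)$ space of rectifiable dimension $n$ for which the limit in Theorem \ref{main} is positive.
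\end{thm}

Since $N_2=10$ and $\min_nN_n=N_3=9$, we obtain the exact range of both phenomena.

\begin{cor}\label{range}
\begin{enumerate}
\item The law \eqref{regular} holds on all compact $\RCD(-1,N)$ spaces if and only if $N<9$. It holds on all those of rectifiable dimension $2$ if and only if $N<10$.
\item Let $2\le n<N$. Some compact $\RCD(-1,N)$ space of rectifiable dimension $n$ has $N(\lambda)\sim c\lambda^{d/2}$ with $c>0$ if and only if $n\le d\le\max\{n,\beta\}$.
\end{enumerate}
\end{cor}

It is conjectured in \cite{DHPW} that the heat trace, normalized by the Hausdorff dimension, converges to a canonical multiple of the Hausdorff measure. Our proof confirms this when $N<N_n$, and when $N>N_n$ and $\dim_HX=\beta$. We do not treat the general conjecture: if $\HH^\beta(\cS)=0$, parts (2) and (3) give only an upper bound.

The constant is universal because Grushin geometry is forced. Theorem \ref{rigid} shows that if $N\ge N_n$, then at $\HH^\beta$-almost every point each tangent cone has smaller rectifiable dimension, or contains a line, or is a Grushin half-space over a non-collapsed $\RCD(0,n-1)$ space.

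\begin{rem}
Non-classical Weyl laws are also known for smooth metrics with a prescribed degeneration; see \cite{CPR,CDT}. Here nothing is assumed about $\cS$. For $\RCD(0,N)$ spaces with a nilpotent group action whose quotient is a ray, Navarro, Pan and Zhu \cite{NPZ} bound $N$ from below in terms of the Hausdorff dimension of an orbit. When $n=2$, their inequality says that this dimension is at most $\beta(2,N)$. Ren \cite{Re} used heat kernel entropy to study collapsed spaces, and identified the derivative of $\log(d\m/d\HH^n)$ along test vector fields. Lemma \ref{chain} is a form of his identity, for which we include a short proof.
\end{rem}

The proof follows the measure $\HH^n$ along the geodesics from a point $o$. In \S\ref{rays} we show that its Jacobian satisfies a Riccati inequality, and therefore has a well-defined flux $\nu_o$ into the cut locus. In \S\ref{covering} this flux is used to bound covering numbers. A geodesic with positive flux is asymptotically an equality case, and this gives the rigidity of \S\ref{cones}. In \S\ref{weyl} we bound the heat trace from above by every $\nu_o$ and from below by the Hausdorff measure. The two bounds agree once $o$ is allowed to vary. Two technical lemmas are proved in the appendix.

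\section{Preliminaries: heat kernels and rays on $\RCD(K,N)$ spaces}

After scaling we assume $-1\le K\le0$. Unless stated otherwise, $X$ has rectifiable dimension $n$ with $2\le n<N$, and need not be compact. Define $k,q,\alpha,p$ and $a>0$ by
\[
k=n-1,\quad q=N-n,\quad (2a+1)^2=\frac{N-1}k,\quad \alpha=ka,\quad p=\alpha(2a+1).
\]
Then
\begin{equation}\label{param}
\beta=k+\alpha,\qquad q=4\alpha(1+a),\qquad p=a\alpha+\frac q4=\frac q2-\alpha .
\end{equation}
The three cases of Theorem \ref{main} are $\alpha<1$, $\alpha=1$ and $\alpha>1$, that is, $\beta<n$, $\beta=n$ and $\beta>n$. Put $\bar\beta=\max\{n,\beta\}$. We write $\Cov(A,r)$ for the least number of $r$-balls covering $A$, and $r_B$ for the radius of a ball $B$. The symbol $\psi(\eps)$ denotes a quantity tending to $0$ with $\eps$.

\subsection{Structure theory}
The set $\cR^*\subset\cR$ on which
\[\theta(x)=\lim_{r\to0}\frac{\m(B_r(x))}{\omega_nr^n}\]
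exists in $(0,\infty)$ has full measure, and $\vv:=\theta^{-1}\m$ equals $\HH^n|_{\cR^*}$ \cite{AHT}. Put $\ell=\log\theta$. We use the splitting theorem \cite{Gi1}, the non-branching of geodesics \cite{De}, and the lower semicontinuity of the rectifiable dimension under pointed measured Gromov--Hausdorff (pmGH) convergence \cite{Ki}. A space of rectifiable dimension one is an interval or a circle, with a density that is continuous and positive in the interior \cite{KL}.

Let $\cD$ be the class of pointed $\RCD(0,N)$ spaces that have rectifiable dimension less than $n$, or have rectifiable dimension $n$ and contain a line. It is closed. Fix a distance inducing pmGH convergence. We call $B_r(x)$ \emph{$\eps$-Euclidean}, respectively \emph{$\eps$-degenerate}, if $|K|r^2\le\eps$ and $(X,\dist/r,\m/\m(B_r(x)),x)$ is $\eps$-close to normalized $\R^n$, respectively to $\cD$. Put
\[
\cS_{\eps,r}=\{x: B_r(x)\text{ is not $\eps$-Euclidean}\},\qquad \cS_\eps=\bigcap_{R>0}\bigcup_{r<R}\cS_{\eps,r}.
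\]
Thus $\cS=\bigcup_\eps\cS_\eps$. Functions $g_i$ on converging spaces \emph{converge in measure} to $g$ if $\zeta(g_i)\to\zeta(g)$ strongly in $L^2_{\rm loc}$ for all bounded continuous $\zeta$.

\subsection{The heat kernel}
Let $P_t$ be the heat flow and $\Heat$ its kernel. For $t\le1$ and $0<\eps<1$,
\[
C_\eps^{-1}e^{-\dist(x,y)^2/(4-\eps)t}\le\m(B_{\sqrt t}(x))\,\Heat(x,y,t)\le C_\eps e^{-\dist(x,y)^2/(4+\eps)t}.
\]
The upper bound also holds for $\sqrt t|\nabla\Heat|$, $t|\partial_t\Heat|$ and $t^2|\partial_t^2\Heat|$ \cite{JLZ,Da}. In particular
\begin{equation}\label{tracecov}
\int_A\Heat(x,x,r^2)\,d\m\le C\Cov(A,r)\qquad(r\le1).
\end{equation}
Heat kernels converge under pmGH convergence \cite{AHT}. By the bounds above, so do their time derivatives.

The Bakry--Ledoux inequality \cite{EKS} gives
\begin{equation}\label{BL}
(\lip P_t\phi)^2+\frac{2t}N(\Delta P_t\phi)^2\le e^{-2Kt}P_t|\nabla\phi|^2 ,
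\end{equation}
where $\lip$ is the local slope. It holds at every point, since the other two terms are continuous. By cutting off, it extends to locally Lipschitz $\phi$ with $|\phi|+|\nabla\phi|^2\le Ce^{\dist(x,\cdot)^2/10t}$.

\subsection{Rays}
Fix $o\in X$. A \emph{ray} is a maximal minimizing geodesic from $o$. Put
\[\tau_o(x)=\sup\{\dist(x,z):\dist(o,x)+\dist(x,z)=\dist(o,z)\}.\]
We use the following facts from \cite{CM}. Almost every point is interior to exactly one ray, and
\[\m=\int h_\xi\,\HH^1|_\xi\,d\qq(\xi),\]
where $\log h_\xi$ is locally semiconcave on the ray $\xi$. We orient rays \emph{towards} $o$, denote the derivative along them by a prime, and put $u=h'/h$. For $f=-\dist(o,\cdot)$ and Lipschitz $\phi$, we have $\phi'=\langle\nabla\phi,\nabla f\rangle$ a.e. Moreover $\Delta f$ is a Radon measure on $X\setminus\{o\}$ with absolutely continuous part $u\m$.

A ray of finite length $L$ is parametrized by $s=\tau_o\in[0,L]$, and $\pi_o$ denotes its endpoint $s=0$. Then
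\begin{equation}\label{ubound}
-C\Big(\frac1{L-s}+\sqrt{|K|}\Big)\le u\le C\Big(\frac1s+\sqrt{|K|}\Big).
\end{equation}
On an infinite ray the lower bound holds with $\dist(o,\cdot)$ in place of $L-s$. Comparing the parts $s<\eps r$ and $r<s<2r$ of each ray gives
\begin{equation}\label{short}
\m(B_r(x)\cap\{\tau_o<\eps r\})\le C\eps\,\m(B_r(x))\qquad(r\le1,\ \dist(o,x)\ge10r).
\end{equation}

\subsection{Second order calculus}
Here $K=0$, and we use the calculus of \cite{Gi2}, with metric tensor $g$. Let $\cV$ be the span of the fields $\chi\nabla f$, where $\chi$ is Lipschitz with compact support and $f\in D(\Delta)$ is Lipschitz. Put $\Omega(V)=\dv V-\tr\nabla V$. Han's bound on the $N$-Ricci tensor \cite{Ha} implies that the form
\begin{equation}\label{Q}
Q(V,V')=\int\Big(\dv V\dv V'-\tr(\nabla V\,\nabla V')-\frac1q\Omega(V)\Omega(V')\Big)d\m
\end{equation}
is nonnegative on $\cV$.

Consider an optimal geodesic plan between bounded densities of bounded support. If $f\in D(\Delta)$, then $(f\circ c)''=\Hess f(c',c')$ along almost every geodesic $c$ of the plan \cite{GT}.

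For $\kappa\in L^2_{\rm loc}$, define $V\kappa$ weakly by $\int\phi\,V\kappa\,d\m=-\int\kappa\dv(\phi V)\,d\m$ for Lipschitz $\phi$.

\begin{lem}\label{chain}
On an $\RCD(0,N)$ space of any positive rectifiable dimension, let $V\in\cV$ and let $b$ be Lipschitz. Suppose $\kappa\in L^r_{\rm loc}$ for some $r>2$ and $V\kappa\in L^1$. If $\Phi\in C^1(\R^3)$ is bounded with bounded gradient, then
\[V\Phi(\kappa,\ell,b)=\partial_1\Phi\,V\kappa+\partial_2\Phi\,\Omega(V)+\partial_3\Phi\,Vb.\]
\end{lem}
The proof is in \S\ref{appchain}.

\section{Geometry of the density along rays}\label{rays}

\subsection{Entropy of the heat kernel}
We regularize $\ell$ by
\[
\sigma_t(x)=-\int\Heat(x,y,t)\log\Heat(x,y,t)\,d\m(y)-\frac n2\log(4\pi et),
\]
and put $I_t=n+2t\partial_t\sigma_t$. The Gaussian bounds and $\int\Heat\,d\m=1$ give $|I_t|+\sqrt t|\nabla\sigma_t|\le C$. Blowing up shows that $\sigma_t\to\ell$ and $I_t\to n$ on $\cR^*$ as $t\to0$.

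For a Lipschitz function $f$, put $f_t=P_tf$ and $D_t=(P_tf^2-f_t^2)/2t$. Fix $x,t$ and constants $c,c'$, and let
\[
\phi_1=-2t\log\Heat(x,\cdot,t),\qquad \phi_2=\tfrac12(f-f_t(x))^2,\qquad \phi=f+c\phi_1+c'\phi_2 .
\]
Write $F_t(x)=(\Delta P_t\phi_2)(x)$.

\begin{lem}\label{key}
At the point $x$,
\[
\big(\lip(f_t+2tc\sigma_t+tc'D_t)\big)^2+\frac{2t}N(\Delta f_t+cI_t+c'F_t)^2\le e^{-2Kt}P_t|\nabla\phi|^2 .
\]
If $c'=0$, or if $|\nabla f|=1$ a.e., then at $x$
\[P_t|\nabla\phi|^2=P_t|\nabla f|^2+2t\big(2c\Delta f_t+c^2I_t+2cc'F_t+c'^2D_t\big).\]
\end{lem}

\begin{proof}
Write $\Heat_z=\Heat(z,\cdot,t)$. Up to an additive constant, $(P_t\phi_1-2t\sigma_t)(z)$ equals $2t\int\Heat_z\log(\Heat_z/\Heat_x)\,d\m$. This lies between $0$ and
\[2t\int(\Heat_z-\Heat_x)^2\,\Heat_x^{-1}\,d\m=O(\dist(x,z)^2).\]
Also $P_t\phi_2-tD_t=\frac12(f_t-f_t(x))^2$. So $P_t\phi$ and $f_t+2tc\sigma_t+tc'D_t$ have the same slope at $x$. Since $\Delta P_t\phi_1(x)=I_t(x)$, the inequality is \eqref{BL}.

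Integration by parts gives $P_t\langle\nabla\phi_1,\nabla\varphi\rangle(x)=2t\Delta P_t\varphi(x)$ for $\varphi=f,\phi_1,\phi_2$. If $|\nabla f|=1$, then $P_t\langle\nabla f,\nabla\phi_2\rangle(x)=0$ and $P_t|\nabla\phi_2|^2(x)=2tD_t(x)$. The formula follows.
\end{proof}

\subsection{A Riccati inequality}
We apply the lemma to a distance function. Smoothing distance functions by the heat flow in the interior of a geodesic goes back to Colding and Naber \cite{CN}.

\begin{prop}\label{riccati}
\begin{enumerate}
\item Take a minimizing geodesic of length at most $1/\rho$. On its part at distance at least $\rho$ from both ends, the total variation of $\sigma_t$ is at most $C(\rho)$ for all $t\le1$.
\item On almost every ray, $\ell$ has a locally absolutely continuous representative, and $w=\ell'$ satisfies, in distributions,
\begin{equation}\label{ric}
u'+\frac{(u-w)^2}k+\frac{w^2}q\le|K|.
\end{equation}
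\end{enumerate}
\end{prop}

\begin{proof}
Let the geodesic join $o$ to $z$. Put $f=-\dist(o,\cdot)$ and $U_t=(f_t-f)/t$. We have $f\le\dist(z,\cdot)-\dist(o,z)$, with equality on the geodesic. Laplacian comparison gives $P_t\dist_y^2\le\dist_y^2+C(\rho)t$ on the geodesic for $y=o,z$, where $\dist_y=\dist(y,\cdot)$. Hence $|U_t|\le C(\rho)$ at distance at least $\rho$ from the ends.

Any locally Lipschitz $\varphi$ satisfies $(\lip\varphi)^2\ge2\varphi'-1$ a.e.\ along the geodesic, and $f'=1$. Dividing Lemma \ref{key} by $2t$ therefore gives
\begin{multline}\label{tric}
U_t'+2c\sigma_t'+c'D_t'\le\frac{e^{-2Kt}-1}{2t}-\frac{(\Delta f_t+cI_t+c'F_t)^2}N\\
+e^{-2Kt}\big(2c\Delta f_t+c^2I_t+2cc'F_t+c'^2D_t\big).
\end{multline}
The functions $I_t,F_t,D_t$ are bounded, so the right side is at most $C(c,c')$. Taking $c=\pm1$ and $c'=0$ gives $2|\sigma_t'|\le C-U_t'$. This proves (1).

At a regular point interior to a ray, $f$ blows up to a linear function of slope one. Hence $F_t\to1$ and $D_t\to1$ there. Lebesgue differentiation of the measure $\Delta f$ gives $\Delta f_t\to u$ a.e., and so $U_t\to u$ a.e. On almost every ray all these limits hold at almost every point, and $\sigma_t\to\ell$ locally boundedly by (1). Put $d=c+c'$. Fatou's lemma in \eqref{tric} yields
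\[
u'+2c\ell'\le|K|+2cu+kc^2+d^2-\frac{(u+kc+d)^2}N
\]
as measures, for all constants $c,d$. Since $c$ is arbitrary, $\ell'$ has no singular part. The singular part of $u'$ is nonpositive.

For the densities we may minimize pointwise. The minimum in $d$ replaces the last two terms by $-(u+kc)^2/(k+q)$. The minimum in $c$ of $2c(u-w)+kc^2-(u+kc)^2/(k+q)$ is $-(u-w)^2/k-w^2/q$.
\end{proof}

The density of $\vv$ along a ray is $J=h/\theta$, and $J'/J=u-w$.

\begin{lem}\label{ode}
On almost every finite ray, $j=\lim_{s\to0}s^\alpha J(s)$ exists in $[0,\infty)$. Moreover:
\begin{enumerate}
\item $t^\alpha J(t)\le Cs^\alpha J(s)$ for $t\le s\le L/2$, where $C$ depends on $N$ and an upper bound for $|K|s^2$;
\item if $j>0$, then $su\to p$ as $s\to0$, and $\int_0^{L/2}(sw-q/2)^2\,ds/s<\infty$;
\item $j\le e^{|K|s^2}(p/u(s))^\alpha J(s)$ whenever $u(s)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
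Let $M=(1+2a)\log(s^\alpha J)-su+|K|s^2/2$. By \eqref{ric} and \eqref{param},
\[
sM'\ge\frac{(s(u-w)+\alpha)^2}k+\frac{(sw-q/2)^2}q\ge\frac{(su-p)^2}{N-1}.
\]
By \eqref{ubound}, $su$ is bounded on $(0,L/2]$. This gives (1), and shows that $j=0$ if $M(0^+)=-\infty$.

Otherwise the terms above are integrable near $0$ against $ds/s$. Since $s(su)'\le C$, it follows that $su\to p$. So $j$ exists and is positive, and (2) holds. Finally, $M(0^+)\le M(s)$ gives $j\le e^{|K|s^2}s^\alpha J(s)e^{\alpha(1-su/p)}$. Now (3) follows from $xe^{1-x}\le1$.
\end{proof}

\subsection{Flux measures}

\begin{lem}\label{bishop}
Let $T_{o,\rho}=\{x:\rho\le\dist(o,x)\le1/\rho,\ \tau_o(x)\ge\rho\}$, where $0<\rho<1$. For every Borel set $A$,
\[\int_X\vv(A\cap T_{o,\rho})\,d\m(o)\le C(\rho)\,\m(A).\]
\end{lem}

\begin{proof}
By Fubini, it suffices to prove $\m(O_x)\le C\theta(x)$ for $x\in\cR^*$, where $O_x=\{o:x\in T_{o,\rho}\}$. Consider the rays from $x$ whose interior meets $O_x$, and parametrize them by the distance $t$ from $x$. This reversal of orientation preserves \eqref{ric}.

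The initial segment $[0,\rho]$ of such a ray extends by $\rho$ beyond $x$ as a minimizing geodesic. Proposition \ref{riccati} therefore gives $\int_0^{\rho/2}|w|\,dt\le C$. By \eqref{ric}, $(t^2u)'\le k+2tw+t^2$. Also $u\le C/t$ near $0$. Thus
\[u(t)\le\frac kt+\frac2{t^2}\int_0^tt'|w(t')|\,dt'+t .\]
The last two terms have bounded integral on $(0,\rho/2)$, and $u\le C$ beyond $\rho/2$. Hence $h(t)\,t_0^k\le Ch(t_0)$ for $t_0\le\rho/2$ and $\rho\le t\le1/\rho$. Integrating in $t$, in $t_0\in(0,r)$ and over the rays gives $\m(O_x)r^n\le C\m(B_r(x))$. Let $r\to0$.
\end{proof}

Call $o\in\cR$ \emph{admissible} if $\vv(T_{o,\rho})<\infty$ for all $\rho$. By the lemma, almost every point is admissible. On finite rays put $j^*=\sup_{s\le L/4}s^\alpha J(s)$, and define
\[\nu_o=(\pi_o)_\#(j\,\qq),\qquad \nu_o^*=(\pi_o)_\#(j^*\qq).\]
These measures do not depend on the normalization of $\m$, and they scale like length to the power $\beta$. They are carried by the $\m$-null set $\{\tau_o=0\}$.

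For $L$ in a compact subset of $(0,\infty)$, Lemma \ref{ode}(1) gives $j^*\le C\int_{L/4}^{L/2}J\,ds$. So both measures are locally finite on $X\setminus\{o\}$ when $o$ is admissible. Averaging Lemma \ref{bishop} over a unit ball whose center is at distance $9$ from $x$ gives a uniform version.

\begin{cor}\label{base}
If $\operatorname{diam}X\ge20$, then for each $x$ there is an admissible $o$ with $8\le\dist(o,x)\le10$ and
\[\nu_o^*(B_3(x))+\vv(B_2(x)\cap\{\tau_o\ge1\})\le C.\]
Consequently $\vv(B_2(x)\cap\{\tau_o\ge r\})\le C\big(1+\int_r^1s^{-\alpha}ds\big)$ for $r\le1$.
\end{cor}

\section{Covering numbers}\label{covering}

\subsection{Almost Euclidean balls}

\begin{lem}\label{euclid}
Let $B_R(x)$ be $\eps$-Euclidean. The following hold with some $\psi=\psi(\eps)$.
\begin{enumerate}
\item There is a countable family of balls with $\sum(r_B/R)^{n-1/2}\le\psi$ and $\sum\m(B)\le\psi\,\m(B_R(x))$ such that, for $r\le R$, each point of $B_R(x)\cap\cS_{\psi,r}$ lies in a member of radius at least $r$.
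\item $|\omega_nR^n\theta/\m(B_R(x))-1|\le\psi$ on $B_R(x)$, outside a set of measure at most $\psi\,\m(B_R(x))$.
\item Every $\m$-null subset of $B_R(x)$ can be covered by balls with $\sum(r_B/R)^n\le\psi$.
\end{enumerate}
\end{lem}
The proof is in \S\ref{appeuclid}.

\begin{cor}\label{conv}
\begin{enumerate}
\item Let $X_i\to Y$, where all these spaces have rectifiable dimension $n$. Then $\theta_i\to\theta$ in measure. If $r_i\to0$, then also $(4\pi r_i^2)^{n/2}\Heat_i(x,x,r_i^2)\theta_i(x)\to1$ in measure.
\item Every $\m$-null subset of $\cR$ is $\HH^n$-null.
\end{enumerate}
\end{cor}

\begin{proof}
(1) By Vitali's theorem, most of a bounded part of $Y$ is covered by finitely many disjoint small $\eps$-Euclidean balls. Apply Lemma \ref{euclid}(2) to these balls and to the corresponding balls of $X_i$. This gives $\theta_i\to\theta$. By Lemma \ref{euclid}(1), $B_{r_i}(x)$ is $\psi$-Euclidean for most $x$. On such balls use Lemma \ref{euclid}(2) and the convergence of heat kernels.

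(2) We may assume that all balls of radius at most $r_0$ centered in the set are $\eps$-Euclidean. Apply Lemma \ref{euclid}(3), recenter the covering balls in the set at the cost of doubling their radii, and repeat. If $\eps$ is small, each step halves $\sum r_B^n$.
\end{proof}

\begin{lem}\label{nondeg}
For $\delta>0$ there is $\Lambda$ with the following property. If $r\le1/\Lambda$, $\dist(o,x)\ge\Lambda r$ and $B_r(x)$ is not $\delta$-degenerate, then $\nu_o^*(B_{\Lambda r}(x))\ge r^\beta/\Lambda$.
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $\Lambda\to\infty$. Rescaled to $r=1$, they subconverge to some $Y\notin\cD$. Since $Y$ contains no line, $\tau_o\le C$ on their unit balls. By \eqref{short} and Corollary \ref{conv}(1), $\vv(B_1(x)\cap\{c\le\tau_o\le C\})\ge c$ for some $c>0$. This quantity is at most $\nu_o^*(B_{C+1}(x))\int_c^Cs^{-\alpha}ds$, which tends to $0$.
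\end{proof}

\subsection{Covering the singular set}

\begin{thm}\label{cover}
For $\eps>0$ there are $C$ and $0<\gamma<\bar\beta$, with $\gamma\ne\beta$, depending only on $\eps,n,N$, such that the following holds. For all $x\in X$ and $R\le1$ there is a countable family $\mathcal F$ of balls with
\[r_B\le CR,\qquad \sum_{B\in\mathcal F}(r_B/R)^\gamma\le CR^{-\max\{\beta,\gamma\}},\]
such that for $r\le R$ each point of $B_1(x)\cap\cS_{\eps,r}$ lies in a member of radius at least $r$. In particular,
\begin{equation}\label{singcount}
\Cov(B_1(x)\cap\cS_{\eps,R},R)\le CR^{-\max\{\beta,\gamma\}},\qquad \HH^{\max\{\beta,\gamma\}}(B_1(x)\cap\cS_\eps)\le C.
\end{equation}
Furthermore,
\begin{equation}\label{total}
\Cov(B_1(x),R)\le CR^{-n}\Big(1+\int_R^1s^{-\alpha}ds\Big).
\end{equation}
\end{thm}

\begin{proof}
We use induction on $n$.

\emph{Step 1: spaces in $\cD$.} For $Y\in\cD$, bounded $A\subset Y$ and $\delta>0$, we claim that as $\rho\to0$,
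\begin{equation}\label{Dcount}
\Cov(A,\rho)=O(\rho^{-\bar\beta}),\qquad \Cov(A\cap\cS_{\delta,\rho},\rho)=o(\rho^{-\bar\beta}).
\end{equation}
If $\beta>n$, we claim also that $\Cov(B_2(y),\rho)=o(\rho^{-\beta})$, uniformly on $\cD$.

Indeed, either $Y$ has dimension $n'<n$, or $Y=\R\times Y'$ with $Y'$ an $\RCD(0,N-1)$ space of dimension $n-1$. We have
\[\beta(n',N)<\beta(n,N),\qquad 1+\beta(n-1,N-1)<\beta(n,N).\]
So the claims follow from \eqref{singcount} and \eqref{total} in lower dimension, or from the description of spaces of dimension at most one.

\emph{Step 2: degenerate balls.} There are $\delta\in(0,1)$ and $\gamma<\bar\beta$ such that every $\delta$-degenerate ball $B$ has countably many \emph{children}, which are balls with two properties:
\begin{itemize}
\item $\sum r_{B'}^\gamma\le\frac12r_B^\gamma$, the sum being over the children $B'$;
\item for $r\le\delta r_B$, each point of $B\cap\cS_{\eps,r}$ lies in a child of radius at least $r$.
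\end{itemize}

If not, take counterexamples of radius $1$ with $\delta_i\to0$ and $\gamma_i\uparrow\bar\beta$, converging to $Y\in\cD$. Fix $\delta'>0$ and a small $\rho$. By \eqref{Dcount}, for large $i$ the counterexample is covered by $C_Y\rho^{-\bar\beta}$ balls of radius $\rho$. Only $o(\rho^{-\bar\beta})$ of them fail to be $\delta'$-Euclidean. Keep these, and replace each of the others by the family of Lemma \ref{euclid}(1). If $\psi(\delta')\le\eps$, the second property holds for large $i$, and
\[\sum r_{B'}^{\gamma_i}\le\big(C_Y\psi(\delta')+o_\rho(1)\big)\rho^{\gamma_i-\bar\beta}.\]
Choosing $\delta'$, then $\rho$, then $i$ gives a contradiction. Increasing $\gamma$ slightly, we may assume $\gamma\ne\beta$.

\emph{Step 3: the family $\mathcal F$.} We may assume $\operatorname{diam}X\ge20$. Otherwise enlarge $X$ to diameter $20$ and cover it by boundedly many unit balls. Take $o$ from Corollary \ref{base} and a small constant $\rho_0$. We may assume $R\le\rho_0$.

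For $\rho=2^{-l}\rho_0\ge4R$, consider the balls with radius in $(\rho/2,\rho]$ that meet $B_1(x)$ and are not $\delta$-degenerate. By Lemma \ref{nondeg} and $\nu_o^*(B_3(x))\le C$, their union is covered by $C\rho^{-\beta}$ balls of radius $\rho/4$. These covering balls, together with $C$ balls of radius $\rho_0$ covering $B_1(x)$, are the \emph{roots}.

Starting from the roots, pass repeatedly from each $\delta$-degenerate ball of radius at least $4R/\delta$ to its children. All the balls obtained satisfy
\[\sum r_B^\gamma\le2\sum_{\rm roots}r_B^\gamma\le CR^{\gamma-\max\{\beta,\gamma\}}.\]
Let $\mathcal F$ consist of those with radius less than $4R/\delta$.

Given $y\in B_1(x)\cap\cS_{\eps,r}$ with $r\le R$, start from a root containing $y$. Suppose the current ball has radius at least $4R/\delta$. If it is $\delta$-degenerate, move to a child of radius at least $r$ containing $y$. If not, move to a root containing $y$ whose radius is at least $R$ and at most half the current radius. The radii decrease geometrically, so the process ends in a member of $\mathcal F$ of radius at least $r$. The bounds \eqref{singcount} follow at once.

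\emph{Step 4.} Fix a small $\eps$. For $y\in B_1(x)\setminus\cS_{\eps,R}$, Lemma \ref{euclid}(2) and \eqref{short} give $\vv(B_R(y)\cap\{\tau_o\ge cR\})\ge cR^n$. So \eqref{total} follows from Corollary \ref{base} and \eqref{singcount}.
\end{proof}

\section{Tangent cones and Grushin half-spaces}\label{cones}

In this section $X$ is compact and $\beta\ge n$. Thus $\alpha\ge1$ and $p>1$.

\subsection{The model spaces}
Let $(Z,\dist_Z,\HH^k)$ be a non-collapsed $\RCD(0,k)$ space. Let $Y=W(Z)$ be the completion $[0,\infty)\times Z$ of the warped product $ds^2+s^{-2a}\dist_Z^2$, with measure $s^p\,ds\,d\HH^k$. Its density is $\theta=s^{q/2}$. Let $\nu_Y$ be the measure $\HH^k$ of $Z$, placed on $\partial Y=\{0\}\times Z$. For $Y\in\cD$ put $\nu_Y=0$.

The map $(s,z)\mapsto(s/\eta,z)$ identifies $(W(Z),\dist/\eta)$ with $W(\eta^{-1-a}Z)$. The distance from $(s,z)$ to $(s',z')$ depends only on $s$, $s'$ and $\dist_Z(z,z')$, and is nondecreasing in the last variable. Hence there is $t_*>0$, independent of $Z$, with the following property. Every closed ball of radius $\rho$ meets $\partial Y$ in a ball of $Z$ of radius at most $t_*\rho^{1+a}$, and every closed ball of $Z$ of that radius arises in this way.

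Put $\varpi=\omega_kt_*^k$. By Bishop's inequality \cite{DG} and the definition of $\HH^k$,
\begin{equation}\label{maximal}
\begin{gathered}
\nu_Y\text{ is the largest measure $\mu$ on $\partial Y$}\\
\text{with }\mu(\bar B_\rho(x))\le\varpi\rho^\beta\text{ for all $x\in Y$ and $\rho>0$.}
\end{gathered}
\end{equation}
Accordingly, on $X$ we define
\[\nu=\frac{\varpi}{\omega_\beta}\,\HH^\beta|_{\cS}.\]

With $\cS_{\eps,\rho}\subset Z$ defined relative to $\R^k$, we also have, uniformly in $Z$ and $z$,
\begin{equation}\label{Zcount}
\Cov(B_1(z),\rho)\le C\rho^{-k},\qquad \Cov(B_1(z)\cap\cS_{\eps,\rho},\rho)=o(\rho^{-k}).
\end{equation}
This is clear if $k=1$. Otherwise apply Theorem \ref{cover} with $(k,k+1)$ in place of $(n,N)$.

\begin{proof}[Proof of Theorem \ref{sharp}]
For flat $Z$, the $N$-Bakry--\'Emery tensor of $W(Z)$ has radial and tangential eigenvalues
\[
s^{-2}\Big(-\alpha(a+1)+\frac q2-\frac q4\Big)=0,\qquad as^{-2}\Big(\frac q2-\alpha-1\Big)=\frac{a(p-1)}{s^2}>0 .
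\]
Choose a smooth positive function $\varphi$ on $(0,3)$, equal to $s$ near $0$ and to $3-s$ near $3$. Equip $(0,3)\times\mathbb T^k$ with the metric $ds^2+\varphi^{-2a}g_{\mathbb T^k}$ and the measure $\varphi^p\,ds\,dz$. Its $N$-Bakry--\'Emery tensor is bounded below by some $K$.

For small $\eps$, the parts $\{\eps\le s\le3-\eps\}$ have convex boundary, so they are $\RCD(K,N)$. Hence so is their limit, the completion $X$. We rescale to have $K\ge-1$. The singular set consists of two tori, on which $\dist$ is comparable to $\dist_{\mathbb T^k}^{1/(1+a)}$. Thus $\HH^\beta(\cS)>0$.
\end{proof}

For $n=2$ this is essentially the construction of \cite{DHPW}. The same argument shows that $W(\R^k)$ is $\RCD(0,N)$.

\subsection{Rigidity}

\begin{thm}\label{rigid}
For each admissible $o$ there is a finite measure $\lambda_o$ with the following property. Call a sequence $(x_i,R_i)$ \emph{tame} if $R_i\to0$, $\inf_i\dist(o,x_i)>0$, and
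\[\sup_iR_i^{-\beta}\lambda_o(B_{\Lambda R_i}(x_i))<\infty\quad\text{for every }\Lambda .\]
Suppose that along a tame sequence the rescalings $X_i=(X,\dist/R_i,\m_i,x_i)$ converge to $Y\notin\cD$. Then, up to a constant factor in the measure, $Y=W(Z)$ for a non-collapsed $\RCD(0,k)$ space $Z$. Moreover:
\begin{enumerate}
\item $\tau_o/R_i$ converges in measure to $s$, and $\pi_o$ to the map $(s,z)\mapsto(0,z)$;
\item if $\phi_i\ge0$ have uniformly bounded supports and converge uniformly to $\phi\in C_c(Y)$, then $\liminf R_i^{-\beta}\int\phi_i\,d\nu_o\ge\int\phi\,d\nu_Y$.
\end{enumerate}
\end{thm}

A finite measure has finite upper $\beta$-density $\HH^\beta$-a.e. So for $\HH^\beta$-a.e.\ $x$, every sequence with $R_i\to0$ and $\dist(x_i,x)\le R_i$ is tame.

\begin{proof}
\emph{Step 1: most rays are almost extremal.} For $l\in\mathbb N$ and $\rho_l\le1/(4l)$, call a ray \emph{$l$-good} if $j>0$ and
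\[
\sup_{s<\rho_l}\big(|su-p|+|s^\alpha J/j-1|\big)+\int_0^{\rho_l}(sw-q/2)^2\frac{ds}s\le\frac1l .
\]
Let $e_l=\sup_{s<\rho_l}s^\alpha J$ on the rays with $L\ge1/l$ that are not $l$-good, and $e_l=0$ on the others. By Lemma \ref{ode} and dominated convergence, we can choose $\rho_l$ with $\int e_l\,d\qq\le4^{-l}$. Put $\lambda_o=\sum_l2^l(\pi_o)_\#(e_l\qq)$.

We now work in $X_i$, and write $\tau_i=\tau_o/R_i$. As $Y$ has no line, the $\tau_i$ are uniformly bounded on bounded sets. Consider the points of $B_\Lambda(x_i)$ with $\tau_i\ge1/\Lambda$ whose ray is not $l$-good. By tameness, for $l$ large and then $i$ large, they have $\vv_i$-measure at most $C(\Lambda)2^{-l}$.

Use \eqref{short}, Corollary \ref{conv}(1) and a diagonal argument. We find $l_i\to\infty$ with $\rho_{l_i}/R_i\to\infty$ such that the union $\cG_i$ of the $l_i$-good rays satisfies $\m_i(B_\Lambda(x_i)\setminus\cG_i)\to0$ for every $\Lambda$.

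\emph{Step 2: the limit equations.} We pass to subsequences freely. The functions $f_i=(\dist(o,x_i)-\dist(o,\cdot))/R_i$ converge to a function $b$ of slope $1$ everywhere. Since $|\nabla f_i|=|\nabla b|=1$, the convergence is strong in $H^{1,2}_{\rm loc}$; see \cite{AH} for this notion and for the approximation of test functions used below. Put $e=\nabla b$ and $\kappa_i=1_{\cG_i}/\tau_i$.

Fix $p'\in(1,p)$. On the rays of $\cG_i$ we have $h(s)\le Cs^{p'}h(1)$ for bounded $s$. So $\kappa_i$ is locally bounded in $L^r$ for some $r>2$. For the same reason, $u-p\kappa_i$ and $w-\frac q2\kappa_i$ tend to $0$ in $L^2_{\rm loc}$ on $\cG_i$. Let $\kappa$ and $\kappa_2\ge\kappa^2$ be weak limits of $\kappa_i$ and $\kappa_i^2$. Locally, $\kappa$ has a positive lower bound.

Integrate by parts along the rays of $\cG_i$, with the weights $1$, $\kappa_i$ and $\arctan\ell_i$. There are no boundary terms, since $h(s)/s\to0$. As $\ell_i\to\ell$ in measure, the limits of these identities are
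\begin{equation}\label{limeq}
\begin{gathered}
\dv e=p\kappa,\qquad \dv(\kappa e)=(p-1)\kappa_2,\\
\dv(e\arctan\ell)=p\kappa\arctan\ell+\frac{q\kappa}{2(1+\ell^2)}.
\end{gathered}
\end{equation}
Thus $b$ is locally in $D(\Delta)$, and $\chi e\in\cV$ for compactly supported Lipschitz $\chi$. Lemma \ref{chain} gives $\Omega(e)=q\kappa/2$, and so $\tr\Hess b=-\alpha\kappa$. Also $\Hess b(e,\cdot)=0$. By \eqref{Q}, \eqref{limeq} and $p=a\alpha+q/4$,
\begin{align*}
Q(\chi e,\chi e)&=\int\Big(\Delta b\,\dv(\chi^2e)-\chi^2|\Hess b|^2-\frac q4\chi^2\kappa^2\Big)d\m\\
&=-\int\chi^2\Big(p(p-1)(\kappa_2-\kappa^2)+|\Hess b+a\kappa(g-e\otimes e)|^2\Big)d\m .
\end{align*}
Since $Q\ge0$, we get $\kappa_2=\kappa^2$, so that $\kappa_i\to\kappa$ strongly. We also get
\begin{equation}\label{hess}
\Hess b=-a\kappa(g-e\otimes e),\qquad Q(\chi e,V)=0\quad\text{for all }V\in\cV .
\end{equation}

\emph{Step 3: all rays end on one level set of $b$.} Let $V\in\cV$ and $v=\langle V,e\rangle$. Then $\langle\nabla_eV,e\rangle=ev$, and \eqref{limeq} gives
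\begin{equation}\label{parts}
\int\kappa\,(ev)\,d\m=-(p-1)\int\kappa^2v\,d\m .
\end{equation}
Take $\chi=1$ near the support of $V$. The second identity in \eqref{hess} becomes
\[\int\big((p+a)\kappa\dv V-(a+\tfrac12)\kappa\,\Omega(V)+a(p-1)\kappa^2v\big)d\m=0 .\]
That is,
\begin{equation}\label{dk}
V\kappa=-A_1\kappa\,\Omega(V)+A_2\kappa^2v,\qquad A_1=\frac{a+1/2}{p+a},\quad A_2=\frac{a(p-1)}{p+a}>0.
\end{equation}

Let $\Psi=\log\kappa+A_1\ell$, and let $\zeta\in C^1(\R)$ be bounded with bounded derivative. Lemma \ref{chain} gives $V\zeta(\Psi)=A_2\zeta'(\Psi)\kappa v$ for all $V\in\cV$. Testing with gradients of $P_t(\chi\zeta(\Psi))$ shows that $\zeta(\Psi)\in H^{1,2}_{\rm loc}$. Its gradient is then $A_2\zeta'(\Psi)\kappa e$.

Write $[e,V]=\nabla_eV-\nabla_Ve$. The identity
\[\int\langle\nabla U,[e,V]\rangle\,d\m=\int\big((eU)\dv V-(VU)\dv e\big)d\m\]
holds for test functions $U$, and by density for $U\in H^{1,2}_{\rm loc}$. Apply it to $U=\zeta(\Psi)$, let $\zeta'\to1$ boundedly, and divide by $A_2$. Since $\langle e,[e,V]\rangle=ev$, the result combined with \eqref{parts} is $\int\kappa\dv V\,d\m=\int\kappa^2v\,d\m$.

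So $V\kappa=-\kappa^2Vb$, and then \eqref{dk} gives $\Omega(V)=\frac q2\kappa Vb$. By Lemma \ref{chain}, the functions $1/\kappa-b$ and $\arctan(\ell+\frac q2\log\kappa)$ have zero derivative along every $V\in\cV$. Hence they are constant. Thus $s:=1/\kappa$ equals $b$ plus a constant, $\tau_i\to s$ in measure, and $\theta=s^{q/2}$ after normalizing the measure.

\emph{Step 4: the distance.} Passing from a Hessian identity to a warped product is familiar from \cite{DG2}. Here it can be done directly.

Taking limits of rays, we see that every point lies on a unit speed half-line parametrized by $s\in[0,\infty)$. By non-branching, this half-line is unique for points with $s>0$, and so it depends continuously on the point. This identifies $\{s>0\}$ with $(0,\infty)\times Z$, where $Z=\{s=1\}$. It also proves (1). Let $T_t(s,z)=(s+t,z)$.

Let $x,x'\in\{s>0\}$ and $d=\dist(x,x')$. Apply \cite{GT} and \eqref{hess} to plans between shrinking balls around $x$ and $x'$. Along their geodesics $s$ is concave, so it stays away from $0$. In the limit we obtain a unit speed minimizing geodesic $c$ from $x$ to $x'$ along which
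\begin{equation}\label{geod}
s''=-\frac as(1-s'^2).
\end{equation}

Every blow-up with base points in a compact subset of $\{s>0\}$ splits off a line, and $s$ converges to the coordinate of that line. This has two consequences. First, locally uniformly as $d\to0$,
\begin{equation}\label{pyth}
d^2=(1+o(1))\big((s(x)-s(x'))^2+\dist(T_{s(x')-s(x)}x,x')^2\big).
\end{equation}
Second, $\dist(T_tx,c(\Lambda|t|))=\Lambda|t|-ts'(0)+O(|t|/\Lambda)+o(t)$ for each large $\Lambda$, and similarly at $x'$. Therefore
\[\dist(T_tx,T_tx')\le d+t(s'(d)-s'(0))+o(t)\]
for both signs of $t$. This determines the derivative of the Lipschitz function $t\mapsto\dist(T_tx,T_tx')$ wherever it exists.

If $s(x)=s(x')$, then \eqref{geod} shows that this derivative is $-\frac asd(1+O(d))$. Hence $\dist((s,z),(s,z'))=(1+o(1))s^{-a}\dist(z,z')$ as $\dist(z,z')\to0$. With \eqref{pyth}, this shows that curves in $\{s>0\}$ have the same length as in the warped product over $Z$ with its length metric. Any two points of $\{s>0\}$ are joined by a minimizing geodesic inside it, and this set is dense. So $Y$ is the completed warped product.

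\emph{Step 5: the measure.} On good rays, $s^{-p}h$ is constant up to a factor $1+o(1)$ on compact subintervals of $(0,\infty)$. Hence $s^{-p}\m$ is invariant under $T_t$, and $\m=s^p\,ds\otimes\m_Z$.

As $\sigma\to\infty$, the spaces $(Y,\sigma^a\dist,\sigma^{a-p}\m,(\sigma,z))$ converge to $\R\times Z$. By the splitting theorem, $(Z,\m_Z)$ is $\RCD(0,N-1)$. Comparing tangent cones and densities, we find that $Z$ has rectifiable dimension $k$ and that $\theta=s^{p+\alpha}\theta_Z$. So $\theta_Z=1$.

By Lemma \ref{chain}, $\Omega=0$ on $Z$, that is, $\Delta=\tr\Hess$. Bochner's inequality with the Hessian term \cite{Gi2} then shows that $Z$ is $\RCD(0,k)$, and $\m_Z=\HH^k$ by \cite{BGHZ}. (This improvement of the dimension for constant density is due to Brena and Gennaioli \cite{BG}.)

Finally, $j=(1+o(1))s^\alpha J$ on good rays, so
\[R_i^{-\beta}\int\phi_i\,d\nu_o\ge(1-o(1))\int_{\cG_i\cap\{1\le\tau_i\le2\}}(\phi_i\circ\pi_o)\,\tau_i^\alpha\,\theta_i^{-1}\,d\m_i .\]
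Now (2) follows from (1), Corollary \ref{conv}(1) and Fatou's lemma.
\end{proof}

\subsection{Measures on the singular set}

\begin{lem}\label{zero}
Let $X_i\to Y$ be rescalings of $X$ by factors tending to infinity, with $Y\in\cD$ or $Y=W(Z)$. Let $\mu_i\perp\m_i$ satisfy $\mu_i(B_\rho(x))\le C\rho^\beta$ for $\rho\le1$, and let $\mu_i\to\mu_\infty$ weakly. If $Y\in\cD$, then $\mu_\infty=0$. If $Y=W(Z)$, then $\mu_\infty$ is carried by $\partial Y$.
\end{lem}

\begin{proof}
Every $\rho$-ball of $Y$ has mass at most $C\rho^\beta$. By Lemma \ref{euclid}(3), applied in $X_i$, an $\eps$-Euclidean one has mass at most $C\psi(\eps)\rho^\beta$. Let $A$ be a compact subset of $Y\in\cD$, or of $W(Z)\setminus\partial Y$. By \eqref{Dcount} or \eqref{Zcount}, $A$ is covered by $O(\rho^{-\beta})$ balls of radius $\rho$, of which only $o(\rho^{-\beta})$ are not $\eps$-Euclidean. Let $\rho\to0$ and then $\eps\to0$.
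\end{proof}

\begin{prop}\label{upper}
Let $\mu$ be a finite measure with $\mu\le\nu_o$ on $X\setminus\{o\}$ for every admissible $o$. Then $\mu\le\nu$.
\end{prop}

\begin{proof}
Corollary \ref{base}, applied at scale $\rho$, gives $\mu(B_\rho(x))\le C\rho^\beta$ for small $\rho$. So $\mu\ll\HH^\beta$ and $\mu\perp\m$. By Corollary \ref{conv}(2), $\mu(\cR)=0$.

It suffices to show that along a tame sequence, every weak limit $\mu_\infty$ of $R_i^{-\beta}\mu$ satisfies $\mu_\infty\le\nu_Y$. Indeed, by \eqref{maximal} this gives $\limsup\mu(B)/r_B^\beta\le\varpi$ at $\mu$-a.e.\ point, as closed balls $B$ containing the point shrink. That implies $\mu\le\nu$.

By Lemma \ref{zero} we may assume $Y=W(Z)$, with $\mu_\infty$ carried by $\partial Y$. Let $U\subset Z$ be bounded and open, and let $O=[0,\frac12)\times U$. We show that $\mu_\infty(O)\le\HH^k(\bar U)$. For this we choose new base points in $X_i$.

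Let $A_i$ be the part of $\{\theta_i<1/2\}$ lying within distance $1/2$ of $[3,4]\times\bar U$. Then $\m_i(A_i)\to0$. Fix $z_0\in Z$ and a large $\Lambda$. By Lemma \ref{bishop}, there are admissible $o_i$ within distance $1/\Lambda$ of $(\Lambda,z_0)$ such that
\begin{equation}\label{ui}
\vv_i(A_i\cap\{\tau_{o_i}\ge1\})\to0 .
\end{equation}
By a diagonal argument we can let $\Lambda=\Lambda_i\to\infty$ so slowly that \eqref{ui} persists and $f_i:=\Lambda_i-\dist_i(o_i,\cdot)$ converges to $s$. Then the rays from $o_i$ converge to pieces of the half-lines $[0,\infty)\times\{z\}$.

Take the rays from $o_i$ that end in a set $O_i$ approximating $O$. Let $\Sigma_i$ be the union of their parts $\{3\le f_i\le4\}$. On $\Sigma_i$ we have $2\le\tau_{o_i}\le5$, and these sets accumulate only on $[3,4]\times\bar U$. By Lemma \ref{ode}(1) and (3),
\begin{equation}\label{fluxbound}
R_i^{-\beta}\nu_{o_i}(O_i)\le(1+o(1))\int_{\Sigma_i}\min\{C,(p/u_+)^\alpha\}\,d\vv_i .
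\end{equation}

We claim that $(p/f_i-u)_+\to0$ in $\m_i$-measure on $\Sigma_i$. Start at $x\in\Sigma_i$, and let $t\ge0$ be arclength towards $o_i$. Let $\chi$ be smooth and compactly supported, with $\chi(0)=1$. Multiplying \eqref{ric} by $\chi^2$ and integrating by parts gives
\[u(x)\ge\int_0^\infty\Big(\frac{(\chi w-q\chi')^2}q-(k+q)\chi'^2-|K|R_i^2\chi^2\Big)dt .\]

By \eqref{ubound}, moving a bounded distance towards $o_i$ compresses $\m_i$ by a bounded factor. Also $\theta_i\to s^{q/2}$ in measure. So for $x$ outside a set of measure $o(1)$, the function $\ell_i-\frac q2\log(f_i(x)+t)$ tends to $0$ in measure on the support of $\chi$. By lower semicontinuity, we may replace $w$ in the integral by $q/(2(f_i(x)+t))$, at a cost of $o(1)$. As $\chi$ approaches $(1+t/f_i(x))^{-a}$, the resulting integral tends to
\[\frac{q/4+aq-a\alpha}{(2a+1)f_i(x)}=\frac p{f_i(x)}.\]
This proves the claim.

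By \eqref{ui} and the claim, the upper limit of the right side of \eqref{fluxbound} is at most
\[\int_{[3,4]\times\bar U}s^{\alpha-q/2+p}\,ds\,d\HH^k=\HH^k(\bar U).\]
Since $\mu\le\nu_{o_i}$ on $O_i$, we get $\mu_\infty(O)\le\HH^k(\bar U)$.
\end{proof}

Call a compact set $E$ \emph{$\eps$-calibrated} if it lies in some $\cS_{\eps'}$ and $\nu(E\cap B)\le(1+\eps)\varpi r_B^\beta$ for all sufficiently small balls $B$. By \eqref{singcount}, $\nu(\cS_{\eps'})<\infty$. The upper density theorem for Hausdorff measures \cite[2.10.18]{Fe} therefore gives, for every $\eps>0$,
\begin{equation}\label{exhaust}
\nu(X)=\sup\{\nu(E):E\text{ is $\eps$-calibrated}\}.
\end{equation}
By Lemma \ref{zero} and \eqref{maximal}, along any tame sequence with limit $Y$,
\begin{equation}\label{calib}
\text{every weak limit of }R_i^{-\beta}\nu|_E\text{ is at most }(1+\eps)\nu_Y .
\end{equation}

\section{Heat trace and Weyl's law of $X$}\label{weyl}

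From now on $X$ is compact.

\subsection{The case $N<N_n$}
We begin with an estimate valid for all $N$. Let $o$ be admissible, $x\notin\cS_{\eps,r}$ and $\dist(o,x)\ge10r$. Lemma \ref{euclid}(2), \eqref{short} and the convergence of heat kernels give
\[(4\pi r^2)^{n/2}\Heat(x,x,r^2)\le(1+\psi(\eps))\int_{B_r(x)\cap\{\tau_o\ge\eps r\}}\frac{d\vv(y)}{\m(B_r(y))}.\]
Let $\varphi\ge0$ be continuous and vanish near $o$, and put $\varphi_r(y)=\sup_{B_r(y)}\varphi$. By Fubini, for small $r$,
\begin{equation}\label{eucpart}
(4\pi r^2)^{n/2}\int_{X\setminus\cS_{\eps,r}}\varphi\,\Heat(x,x,r^2)\,d\m\le(1+\psi(\eps))\int_{\{\tau_o\ge\eps r\}}\varphi_r\,d\vv .
\end{equation}

\begin{thm}\label{sub}
If $N<N_n$, then $(4\pi t)^{n/2}\int_X\Heat(x,x,t)\,d\m\to\HH^n(X)\in(0,\infty)$ as $t\to0$.
\end{thm}

\begin{proof}
Since $\alpha<1$, Corollary \ref{base} gives $\vv(X)<\infty$. Here $\max\{\beta,\gamma\}<n$, so $\HH^n(\cS)=0$ by \eqref{singcount}. With Corollary \ref{conv}(2), this gives $\HH^n(X)=\vv(X)$.

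By \eqref{tracecov} and \eqref{singcount}, the set $\cS_{\eps,r}$ contributes $o(r^{-n})$ to the heat trace at time $r^2$. Use \eqref{eucpart} with two base points and a partition of unity. It follows that the upper limit is at most $\vv(X)$. The lower bound follows from Fatou's lemma, since $(4\pi t)^{n/2}\Heat(x,x,t)\to1/\theta(x)$ on $\cR^*$.
\end{proof}

\subsection{Heat trace of the models}
Let $N>N_n$. We define
\[c_W=\int_0^\infty\Heat_{W(\R^k)}\big((s,0),(s,0),1\big)s^p\,ds,\qquad \mu_r=c_W^{-1}r^\beta\,\Heat(x,x,r^2)\,\m .\]
We write $\mu_r^Y$ for the same measure on a space $Y$.

\begin{lem}\label{model}
We have $0<c_W<\infty$. Let $Y\in\cD$, or let $Y=W(Z)$ be $\RCD(0,N)$. If $\phi:Y\to[0,1]$ is $1$-Lipschitz and supported in a closed ball of radius $2$, then
\[\Big|\int\phi\,d\mu_\eta^Y-\int\phi\,d\nu_Y\Big|\le\psi(\eta),\]
uniformly in $Y$ and $\phi$.
\end{lem}

\begin{proof}
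Let $U$ be a ball of $Z$ of bounded radius, and let $\eta\le\sigma\le5$. The layer $[\sigma,2\sigma]\times U$ is covered by $C(\sigma/\eta)(\eta\sigma^a)^{-k}$ balls of radius $\eta$. By \eqref{tracecov}, its mass for $\eta^\beta\Heat(x,x,\eta^2)\m$ is at most $C(\eta/\sigma)^{\alpha-1}$. So $[\Lambda\eta,5]\times U$ has mass at most $C\Lambda^{1-\alpha}$. For $Z=\R^k$, dilation now gives $c_W<\infty$.

If $Y\in\cD$, use \eqref{tracecov} and Step 1 of Theorem \ref{cover}. If $Y=W(Z)$ and the support of $\phi$ lies in $\{s\ge1\}$, it is covered by $C\eta^{-n}=o(\eta^{-\beta})$ balls of radius $\eta$. Otherwise the support lies in some $[0,5]\times U$, and it remains to treat $\{s\le\Lambda\eta\}$.

In the coordinates of $Y'=W(\eta^{-1-a}Z)$ we have
\[\mu_\eta^Y=c_W^{-1}\Heat_{Y'}(x,x,1)\,s^p\,ds\,d\HH^k_Z.\]
Take \eqref{Zcount} with $\rho=\eta^{1+a}$, so that $\rho^k=\eta^\beta$. It shows that the points $z\in\cS_{\eps,\rho}$ contribute $o(1)$ to both integrals.

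Near any other $z$, the space $\eta^{-1-a}Z$ with its Hausdorff measure is close to $\R^k$, by volume convergence \cite{DG}. Hence $\int_0^\Lambda\Heat_{Y'}((s,z),(s,z),1)s^p\,ds$ is close to its value on $W(\R^k)$. Let $\eta\to0$, then $\eps\to0$, then $\Lambda\to\infty$.
\end{proof}

\subsection{The case $N\ge N_n$}
For $N>N_n$ we keep the measures $\mu_r$ above. For $N=N_n$ we put
\[\mu_r=\frac{(4\pi r^2)^{n/2}}{\log(1/r)}\,\Heat(x,x,r^2)\,\m .\]

\begin{thm}\label{sing}
If $N\ge N_n$, then $\nu(X)<\infty$ and $\mu_r\to\nu$ weakly as $r\to0$.
\end{thm}

The next lemma converts statements about tame sequences into estimates of sums.

\begin{lem}\label{average}
Let $o$ be admissible. For small $R$, let $\mathcal N_R$ be an $R$-separated set of at most $C_0R^{-\beta}$ points, all at distance at least $1/C_0$ from $o$. Let $\Theta_R\le C_0$ be a function on $\mathcal N_R$. Suppose $\limsup\Theta_{R_i}(x_i)\le\delta$ along all tame sequences with $x_i\in\mathcal N_{R_i}$, where $\delta\ge0$. Then
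\[\limsup_{R\to0}R^\beta\sum_{x\in\mathcal N_R}\Theta_R(x)\le C_0\delta .\]
\end{lem}

\begin{proof}
By the Bishop--Gromov inequality, $\sum_x\lambda_o(B_{lR}(x))\le Cl^N\lambda_o(X)$ for $l\in\mathbb N$. So all but $CR^{-\beta}/M$ of the points satisfy $\lambda_o(B_{lR}(x))\le Ml^{N+2}R^\beta$ for every $l$. Any sequence of such points is tame. Let $R\to0$ and then $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing}]
By \eqref{tracecov} and \eqref{total}, $\mu_r(X)$ is bounded. We prove two inequalities:
\begin{align}
\limsup_{r\to0}\int\varphi\,d\mu_r&\le\int\varphi\,d\nu_o,\label{U}\\
\liminf_{r\to0}\mu_r(X)&\ge\frac{\nu(E)}{1+\eps}.\label{L}
\end{align}
Here $o$ is any admissible point, $\varphi\ge0$ is continuous and vanishes near $o$, and $E$ is $\eps$-calibrated.

These imply the theorem. By \eqref{U} and Proposition \ref{upper}, every weak limit of $\mu_r$ is at most $\nu$. By \eqref{L} and \eqref{exhaust}, its total mass is at least $\nu(X)$.

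For each $R$, fix a maximal $R$-separated set. Take a partition of unity $\{\phi_x\}$ indexed by it, with $\phi_x$ supported in $B_{2R}(x)$ and $C/R$-Lipschitz. Note that $E$ has positive distance from $o$.

\emph{The case $N>N_n$.} By \eqref{total}, there are at most $CR^{-\beta}$ indices, and $\mu_r(B_{2R}(x))\le CR^\beta$ for $r\le R$. Fix a small $\eta$. For the indices $x$ with $\varphi\phi_x\ne0$, put
\[\Theta_R(x)=R^{-\beta}\Big(\int\varphi\phi_x\,d\mu_{\eta R}-\int\varphi\phi_x\,d\nu_o\Big).\]
Along a tame sequence with limit $Y$, the measures $R^{-\beta}\mu_{\eta R}$ converge to $\mu_\eta^Y$. Theorem \ref{rigid}(2) and Lemma \ref{model} give $\limsup\Theta\le C\psi(\eta)$. Apply Lemma \ref{average} and let $\eta\to0$. This proves \eqref{U}.

For \eqref{L}, take the indices with $\phi_x\not\equiv0$ on $E$, and put
\[\Theta_R(x)=R^{-\beta}\Big(\frac1{1+\eps}\int_E\phi_x\,d\nu-\int\phi_x\,d\mu_{\eta R}\Big).\]
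The same argument applies, with \eqref{calib} in place of Theorem \ref{rigid}(2).

\emph{The case $N=N_n$.} By \eqref{tracecov} and \eqref{singcount}, $\mu_r(\cS_{\eps,r})\le C(\eps)/\log(1/r)$. We have $sJ\to j$ on each ray, and $sJ\le j^*$ for $s\le L/4$. Since $o$ is admissible, dominated convergence gives
\[\frac1{\log(1/r)}\int_{\{\tau_o\ge\eps r\}}\varphi_r\,d\vv\to\int\varphi\,d\nu_o .\]
So \eqref{U} follows from \eqref{eucpart}.

For \eqref{L}, cover $E$ by the families $\mathcal F$ of Theorem \ref{cover} at scale $R$, and fix $\eta>0$. At most $C\eta^{-\gamma}R^{-n}$ members have radius at least $\eta R$. The others satisfy $\sum r_B^n\le C\eta^{n-\gamma}$. So there is a set $\mathcal N_R$ of at most $C(\eta)R^{-n}$ indices, each within distance $2R$ of $E$, such that
\[\sum_{x\in\mathcal N_R}\int_E\phi_x\,d\nu\ge\nu(E)-C\eta^{n-\gamma}.\]

Write $\hat\mu_r=\log(1/r)\mu_r$ and $A_R=\{R<\tau_o\le2R\}$, and put
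\[\Theta_R(x)=R^{-n}\Big(\frac{\log2}{1+\eps}\int_E\phi_x\,d\nu-\inf_{r\le R/|\log R|}\int_{A_R}\phi_x\circ\pi_o\,d\hat\mu_r\Big).\]
Take a tame sequence with limit $Y$ along which $\phi_x\to\phi$. If $Y=W(Z)$, use Theorem \ref{rigid}(1), Corollary \ref{conv}(1) and Fatou's lemma. They show that $R^{-n}$ times the infimum has lower limit at least $\int_1^2s^{-1}ds\int\phi\,d\nu_Y$. This bound is trivial if $Y\in\cD$. So $\limsup\Theta\le0$ by \eqref{calib}.

Apply Lemma \ref{average} and let $\eta\to0$. We obtain
\[\liminf_{R\to0}\ \inf_{r\le R/|\log R|}\hat\mu_r(A_R)\ge\frac{\log2}{1+\eps}\,\nu(E).\]
The sets $A_R$ with dyadic $R$ are disjoint. Sum over the dyadic $R\in[r^{1-\delta},r^\delta]$ and let $\delta\to0$. This proves \eqref{L}.
\end{proof}

\subsection{Weyl's law}

\begin{proof}[Proof of Theorem \ref{main}]
The heat trace equals $\sum_ie^{-\lambda_it}$. Let $L$ be slowly varying and $A\in[0,\infty)$. Karamata's theorem states that if $t^{d/2}\sum_ie^{-\lambda_it}/L(1/t)\to A$, then $N(\lambda)/(\lambda^{d/2}L(\lambda))\to A/\Gamma(1+d/2)$. Theorems \ref{sub} and \ref{sing} therefore give the three limits, with
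\begin{equation}\label{constants}
c(n,N_n)=\frac{\varpi}{2(2\pi)^n},\qquad c(n,N)=\frac{\varpi\,c_W}{\pi^{\beta/2}}\quad(N>N_n).
\end{equation}
By Corollary \ref{conv}(2), $\HH^n$ is $\sigma$-finite on $\cR$. Hence $\HH^\beta(X)=\HH^\beta(\cS)$ when $\beta>n$.
\end{proof}

For $n=2$ and $N=10$ the limit is $\nu(X)/8\pi$. The example of \cite{DHPW} has two singular circles, each of $\nu$-measure $1$, so we recover its constant $1/4\pi$.

\begin{proof}[Proof of Corollary \ref{range}]
Part (1) follows from Theorems \ref{main} and \ref{sharp}, together with \cite{IKY} for $n=1$. If $N=n$, first increase $N$ slightly.

In (2), Fatou's lemma applied to the heat trace gives $d\ge n$, and Theorem \ref{main} gives $d\le\max\{n,\beta\}$. A flat torus realizes $d=n$. For $n<d\le\beta$, apply Theorem \ref{sharp} with the $N'\le N$ for which $\beta(n,N')=d$.
\end{proof}

\appendix
\section{Proofs of Lemmas \ref{euclid} and \ref{chain}}

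\subsection{Proof of Lemma \ref{euclid}}\label{appeuclid}
It suffices to consider $R=1$ and a sequence $(X_i,\m_i,x_i)\to(\R^n,\mathcal L^n,0)$ with $K_i\to0$. We use the splitting map technique of \cite{BPS1,BPS2}. It provides uniformly Lipschitz harmonic maps $U_i:B_{10}(x_i)\to\R^n$ converging to the identity. Their Gram matrices $A_i$ satisfy, for some $\eta_i\to0$,
\[\int_{B_9(x_i)}\big(|\Hess U_i|^2+|A_i-\mathrm{Id}|\big)d\m_i\le\eta_i^2 .\]

For $y\in B_2(x_i)$, let $\rho(y)$ be the supremum of the $r\le2$ for which
\[r\int_{B_r(y)}|\Hess U_i|^2d\m_i>\eta_i\,\m_i(B_r(y)).\]
Put $\rho(y)=0$ if there is no such $r$. Since $\m_i(B_r(y))\ge cr^N$, we have $\sup\rho\to0$. The Poincar\'e inequality, summed over dyadic scales, bounds the mean of $|A_i-\mathrm{Id}|$ on $B_r(y)$ by $C\eta_i^{1/2}$ whenever $\rho(y)\le r\le1$.

Consequently, any limit of rescalings at such points and scales splits off $\R^n$. By lower semicontinuity of the dimension, it equals $\R^n$, and the rescaled $U_i$ converge to an isometry. So there are $\eps_i\to0$ with two properties:
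\begin{itemize}
\item $B_r(y)$ is $\eps_i$-Euclidean whenever $\rho(y)\le r\le1$;
\item $U_i$ is $(1+\eps_i)$-bi-Lipschitz on $G_i=\{\rho=0\}$.
\end{itemize}

The first property gives $\m_i(B_{\rho(y)}(y))\ge c\rho(y)^{n+1/2}$. Choose disjoint balls $B_{\rho(y_l)}(y_l)$ by the $5r$-covering lemma. Then
\[c\sum_l\rho(y_l)^{n-1/2}\le\sum_l\frac{\m_i(B_{\rho(y_l)}(y_l))}{\rho(y_l)}\le\eta_i .\]
The balls $B_{5\rho(y_l)}(y_l)$ satisfy (1), and they cover $B_2(x_i)\setminus G_i$.

For (2) and (3) we use Allard's strong constancy argument, in the form given in \cite{DR}. Let $\chi\ge0$ be smooth on $\R^n$, supported in $B_{3/2}$ and equal to $1$ on $B_{5/4}$. Put
\[\lambda_i=\chi\,(U_i)_\#(\m_i|_{B_2(x_i)}),\qquad T_i=\chi\,(U_i)_\#(A_i\m_i|_{B_2(x_i)}).\]
Since $U_i$ is harmonic, $\dv T_i$ has bounded mass. The mass of $\lambda_i\mathrm{Id}-T_i$ tends to $0$. Mollify these measures at arbitrary scales tending to $0$, and write
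\[\lambda_i=\Delta^{-1}\dv\dv(\lambda_i\mathrm{Id}-T_i)+\Delta^{-1}\dv(\dv T_i).\]
The first term tends to $0$ in distributions. By the weak $(1,1)$ Calder\'on--Zygmund estimate, it also tends to $0$ in measure. The second term is precompact in $L^1_{\rm loc}$.

As $\lambda_i\to\chi$ weakly, it follows that $\lambda_i\to\chi$ in measure. These functions are nonnegative and their masses converge, so they converge in $L^1$. The mollification scales were arbitrary. Hence the original $\lambda_i$ converge to $\chi\mathcal L^n$ in total variation.

The same is then true of $\chi\,(U_i)_\#(\m_i|_{G_i})$. Its density on $U_i(G_i\cap\cR^*)$ is $(1+o(1))\chi\cdot\theta_i\circ U_i^{-1}$, which proves (2).

If $F\subset B_1(x_i)$ is $\m_i$-null, then $U_i(F\cap G_i)$ is null for this push-forward. So it has Lebesgue measure $o(1)$, and $\HH^n(F\cap G_i)=o(1)$. The rest of $F$ is covered by the balls of (1). This proves (3). \qed

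\subsection{Proof of Lemma \ref{chain}}\label{appchain}
We first show that for $f\in D(\Delta)$,
\begin{equation}\label{weakconv}
\langle\nabla\sigma_t,\nabla f\rangle\rightharpoonup\Delta f-\tr\Hess f\quad\text{in }L^2\text{ as }t\to0 .
\end{equation}
Let $f$ be a test function, and put $\Gamma_t=(P_t|\nabla f|^2-|\nabla f_t|^2)/2t$. Lemma \ref{key} with $c'=0$ holds in every dimension, and gives a.e.
\[\Gamma_t+2c\big(\Delta f_t-\langle\nabla\sigma_t,\nabla f_t\rangle\big)+c^2I_t\ge0\qquad(c\in\R).\]
By the spectral theorem, $\int\Gamma_t\,d\m\le\|\Delta f\|_2^2$. Likewise $t^{-1/2}\|\nabla(f-f_t)\|_2$ is at most $\|\Delta f\|_2$ and tends to $0$. Since $|I_t|+\sqrt t|\nabla\sigma_t|\le C$, it follows that $\|\langle\nabla\sigma_t,\nabla f\rangle\|_2\le C\|\Delta f\|_2$. So it suffices to prove \eqref{weakconv} for test functions.

Take a sequence $t\to0$ along which $\Delta f-\langle\nabla\sigma_t,\nabla f\rangle$ converges weakly for every test function $f$. Call the limit $\mathsf Lf$. Then
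\[\mathsf L(f_1f_2)=f_1\mathsf Lf_2+f_2\mathsf Lf_1+2\langle\nabla f_1,\nabla f_2\rangle.\]
The measures $\Gamma_t\m$ converge to the measure $\Gamma_2(f)$. So the density $\gamma_2(f)$ of its absolutely continuous part satisfies $\gamma_2(f)+2c\,\mathsf Lf+nc^2\ge0$.

We now use Bakry's self-improvement argument, as in \cite{Sa,Ha}. Add to $f$ a quadratic polynomial with rational coefficients in other test functions, and use the chain rule for $\gamma_2$. At a given point, let the coefficients approach values for which the gradient of the polynomial vanishes there. This gives, a.e.\ and for every symmetric tensor $A$,
\[\gamma_2(f)+2\langle\Hess f,A\rangle+|A|^2+2c(\mathsf Lf+\tr A)+nc^2\ge0 .\]
Taking $A=-cg$ yields $\gamma_2(f)+2c(\mathsf Lf-\tr\Hess f)\ge0$ for all $c$. So $\mathsf Lf=\tr\Hess f$, and \eqref{weakconv} follows. In particular, $V\sigma_t\rightharpoonup\Omega(V)$ in $L^2$ for $V\in\cV$.

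We may assume that $\kappa$ has compact support. The field $V$ is bounded, $\dv V$ and $\nabla V$ lie in $L^2$, and $\kappa\in L^r$ with $r>2$. Under these hypotheses, the commutator estimate of Ambrosio and Trevisan \cite[Lemma 5.8]{AT} gives
\[\dv((P_\eps\kappa)V)-P_\eps\dv(\kappa V)\to0\quad\text{in }L^1_{\rm loc}.\]
Hence $V(P_\eps\kappa)\to V\kappa$ in $L^1$. Apply the ordinary chain rule to $\Phi(P_\eps\kappa,\sigma_t,b)$. Let $\eps\to0$, and then let $t\to0$, using \eqref{weakconv} and the fact that $\sigma_t\to\ell$ a.e. \qed

\begin{thebibliography}{DHPW}

\bibitem[AH]{AH} L. Ambrosio and S. Honda. Local spectral convergence in $\RCD^*(K,N)$ spaces. \emph{Nonlinear Anal.} 177 (2018).

\bibitem[AHT]{AHT} L. Ambrosio, S. Honda and D. Tewodrose. Short-time behavior of the heat kernel and Weyl's law on $\RCD^*(K,N)$ spaces. \emph{Ann. Global Anal. Geom.} 53 (2018).

\bibitem[AT]{AT} L. Ambrosio and D. Trevisan. Well-posedness of Lagrangian flows and continuity equations in metric measure spaces. \emph{Anal. PDE} 7 (2014).

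\bibitem[BG]{BG} C. Brena and L. Gennaioli. Improvement of the dimension bound for unweighted RCD spaces. arXiv:2608.30684.

\bibitem[BGHZ]{BGHZ} C. Brena, N. Gigli, S. Honda and X. Zhu. Weakly non-collapsed RCD spaces are strongly non-collapsed. \emph{J. Reine Angew. Math.} 794 (2023).

\bibitem[BPS1]{BPS1} E. Bru\`e, E. Pasqualetto and D. Semola. Rectifiability of $\RCD(K,N)$ spaces via $\delta$-splitting maps. \emph{Ann. Fenn. Math.} 46 (2021).

\bibitem[BPS2]{BPS2} E. Bru\`e, E. Pasqualetto and D. Semola. Rectifiability of the reduced boundary for sets of finite perimeter over $\RCD(K,N)$ spaces. \emph{J. Eur. Math. Soc.} 25 (2023).

\bibitem[BS]{BS} E. Bru\`e and D. Semola. Constancy of the dimension for $\RCD(K,N)$ spaces via regularity of Lagrangian flows. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem[CM]{CM} F. Cavalletti and A. Mondino. New formulas for the Laplacian of distance functions and applications. \emph{Anal. PDE} 13 (2020).

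\bibitem[CPR]{CPR} Y. Chitour, D. Prandi and L. Rizzi. Weyl's law for singular Riemannian manifolds. arXiv:1903.05639.

\bibitem[CN]{CN} T. H. Colding and A. Naber. Sharp H\"older continuity of tangent cones for spaces with a lower Ricci curvature bound and applications. \emph{Ann. of Math.} 176 (2012).

\bibitem[CDT]{CDT} Y. Colin de Verdi\`ere, C. Dietze and E. Tr\'elat. Weyl asymptotics for singular metrics with a variable boundary degeneracy exponent. arXiv:2603.15256.

\bibitem[DHPW]{DHPW} X. Dai, S. Honda, J. Pan and G. Wei. Singular Weyl's law with Ricci curvature bounded below. arXiv:2208.13962.

\bibitem[Da]{Da} E. B. Davies. Non-Gaussian aspects of heat kernel behaviour. \emph{J. London Math. Soc.} 55 (1997).

\bibitem[De]{De} Q. Deng. H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to non-branching. arXiv:2009.07956.

\bibitem[DG1]{DG2} G. De Philippis and N. Gigli. From volume cone to metric cone in the nonsmooth setting. \emph{Geom. Funct. Anal.} 26 (2016).

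\bibitem[DG2]{DG} G. De Philippis and N. Gigli. Non-collapsed spaces with Ricci curvature bounded from below. \emph{J. \'Ec. polytech. Math.} 5 (2018).

\bibitem[DR]{DR} G. De Philippis and F. Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.} 184 (2016).

\bibitem[EKS]{EKS} M. Erbar, K. Kuwada and K.-T. Sturm. On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces. \emph{Invent. Math.} 201 (2015).

\bibitem[Fe]{Fe} H. Federer. \emph{Geometric measure theory}. Springer, 1969.

\bibitem[Gi1]{Gi1} N. Gigli. The splitting theorem in non-smooth context. arXiv:1302.5555.

\bibitem[Gi2]{Gi2} N. Gigli. Nonsmooth differential geometry. \emph{Mem. Amer. Math. Soc.} 251 (2018).

\bibitem[GT]{GT} N. Gigli and L. Tamanini. Second order differentiation formula on $\RCD^*(K,N)$ spaces. \emph{J. Eur. Math. Soc.} 23 (2021).

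\bibitem[Ha]{Ha} B.-X. Han. Ricci tensor on $\RCD^*(K,N)$ spaces. \emph{J. Geom. Anal.} 28 (2018).

\bibitem[IKY]{IKY} A. Iwahashi, Y. Kitabeppu and A. Yonekura. One dimensional RCD spaces always satisfy the regular Weyl's law. arXiv:2302.09494.

\bibitem[JLZ]{JLZ} R. Jiang, H. Li and H. Zhang. Heat kernel bounds on metric measure spaces and some applications. \emph{Potential Anal.} 44 (2016).

\bibitem[Ki]{Ki} Y. Kitabeppu. A sufficient condition to a regular set being of positive measure on RCD spaces. \emph{Potential Anal.} 51 (2019).

\bibitem[KL]{KL} Y. Kitabeppu and S. Lakzian. Characterization of low dimensional $\RCD^*(K,N)$ spaces. \emph{Anal. Geom. Metr. Spaces} 4 (2016).

\bibitem[NPZ]{NPZ} D. Navarro, J. Pan and X. Zhu. Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12. arXiv:2606.27724.

\bibitem[PW]{PW} J. Pan and G. Wei. Examples of Ricci limit spaces with non-integer Hausdorff dimension. \emph{Geom. Funct. Anal.} 32 (2022).

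\bibitem[Re]{Re} T. Ren. The regular set of Ricci limit spaces. arXiv:2610.41449.

\bibitem[Sa]{Sa} G. Savar\'e. Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces. \emph{Discrete Contin. Dyn. Syst.} 34 (2014).

\bibitem[ZZ]{ZZ} H.-C. Zhang and X.-P. Zhu. Weyl's law on $\RCD^*(K,N)$ metric measure spaces. \emph{Comm. Anal. Geom.} 27 (2019).

\end{thebibliography}
\end{document}
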